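# The Saturn ring around a large colloid: sharp asymptotics and Morse index one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alama, Bronsard, Golovaty and Lamy constructed Saturn ring solutions of the Landau–de Gennes equations outside a ball by minimizing under quadrupolar symmetry. They determined the energy up to $O(1)$ as the correlation length $\xi$ tends to zero, and left stability open. We determine the energy up to $o(1)$ and prove that the limit map is unique. We show that the defect is a single circle at distance $(1+o(1))/\ln(1/\xi)$ from the particle, and we identify its core. We then prove that these solutions are unstable for small $\xi$. Their Morse index among all three-dimensional perturbations is exactly one, and the negative eigenvalue tends to $-1$.

## 1. Introduction

### 1.1 The problem and known results

Let $\Omega=\{X\in\mathbb R^3:|X|>1\}$ and let $\mathcal S_0$ be the space of traceless symmetric $3\times3$ matrices. Consider

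$$E_\xi(Q)=\int_\Omega|\nabla Q|^2+\xi^{-2}f(Q),\qquad f(Q)=-\tfrac12|Q|^2-\operatorname{tr}Q^3+\tfrac34|Q|^4+\tfrac29 .$$

The potential $f\ge0$ vanishes, nondegenerately, exactly on $\mathcal U=\{n\otimes n-\frac13I:n\in\mathbb S^2\}$. Put $Q_\infty=e_3\otimes e_3-\frac13I$ and $S=\operatorname{diag}(1,1,-1)$, and let $R_\varphi$ be the rotation by $\varphi$ about $e_3$.

The class $\mathcal H_{sym}$ consists of the maps $Q:\Omega\to\mathcal S_0$ such that

- $\int_\Omega|\nabla Q|^2+|X|^{-2}|Q-Q_\infty|^2<\infty$;
- $Q=X\otimes X-\frac13I$ on $\partial\Omega$;
- $Q(OX)=OQ(X)O^t$ for $O=S$ and for every $O=R_\varphi$.

Throughout, $Q_\xi$ is any minimizer of $E_\xi$ in $\mathcal H_{sym}$, $\mathcal C$ is the equator of $\partial\Omega$, and

$$L=\ln(1/\xi),\qquad \varepsilon=2\xi/\sqrt3 .$$

To my knowledge, the best previous result on $Q_\xi$ as $\xi\to0$ is the following. We use it below.

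**Theorem 0** (Alama–Bronsard–Golovaty–Lamy [1, Theorem 1.1]).

1. $\frac1{2\pi}E_\xi(Q_\xi)=\pi L+\pi\ln L+O(1)$.
2. The energy outside any fixed neighbourhood of $\mathcal C$ stays bounded.
3. After extraction of a subsequence, $Q_\xi\to Q_\star=n\otimes n-\frac13I$ in $C^{1,\alpha}_{loc}(\overline\Omega\setminus\mathcal C)$. Here $n$ is a harmonic map into $\mathbb S^2$, smooth in $\overline\Omega\setminus\mathcal C$.

The authors of [1] leave open "the important question of stability", and report simulations suggesting that $Q_\xi$ may be locally stable. Stark [18] studied the metastability of the ring numerically in a director model.

Related rigorous results concern small particles and the dipole [2], and the leading-order energy in a magnetic field [4]. Huang and Yu [11] construct rings under the Lyuksyutov constraint with weak anchoring. Logarithmic attraction of vortices to the boundary in weighted Ginzburg–Landau problems goes back to [5, 6].

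### 1.2 New results

We use the coordinates

$$X=e^x(\cos y\cos\varphi,\ \cos y\sin\varphi,\ \sin y),\qquad \zeta=x+iy\in\Sigma=(0,\infty)\times(-\tfrac\pi2,\tfrac\pi2).$$

The equator is $\zeta=0$. Set $\rho=e^x\cos y$, $N_\delta=\Sigma\cap\{|\zeta|<\delta\}$ and $N=N_{1/2}$. Write $Q_\xi=R_\varphi\,q_\xi(\zeta)\,R_\varphi^t$.

Call a matrix in $\mathcal S_0$ *planar* if its $12$ and $23$ entries vanish, and *transverse* if it is orthogonal to all planar matrices. We parametrize planar matrices by $w=w_1+iw_2\in\mathbb C$ and $t\in\mathbb R$:

$$q+\tfrac13I=\frac12\begin{pmatrix}1-t-w_1&0&w_2\\0&2t&0\\w_2&0&1-t+w_1\end{pmatrix}.$$

The pair $(w,t)=(e^{i\phi},0)$ corresponds to the director $(\sin\frac\phi2,0,\cos\frac\phi2)$. Define

$$F(\phi;A)=\int_A\Big(\tfrac12|\nabla\phi|^2+\frac{1-\cos\phi}{\cos^2y}\Big)\rho\,dx\,dy,\qquad 
\mathcal W(\phi)=\lim_{\delta\to0}\Big(F(\phi;\Sigma\setminus N_\delta)-2\pi\ln\frac1\delta\Big).$$

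The admissible class $\mathcal A$ consists of the $\phi\in H^1_{loc}(\Sigma)$ that are odd in $y$, have $F(\phi;\Sigma\setminus N_\delta)<\infty$ for every $\delta>0$, and satisfy $0\le\phi\le\pi$ and $\phi(0,y)=\pi-2y$ for $y>0$. The limit defining $\mathcal W$ exists in $(-\infty,\infty]$; see §4.1.

Let $V(z)=|V|(|z|)\,z/|z|$ be the standard degree-one solution of $\Delta V+(1-|V|^2)V=0$ in $\mathbb C$. Let

$$\gamma=\lim_{s\to\infty}\Big(\int_{|z|<s}\tfrac12|\nabla V|^2+\tfrac14(1-|V|^2)^2-\pi\ln s\Big)$$

be the Bethuel–Brezis–Hélein constant [7, 15].

**Theorem A.**

(a) For every $\xi$, the map $q_\xi$ is planar.

(b) $\mathcal W$ has a unique minimizer $\phi_\star$ in $\mathcal A$. The whole family $Q_\xi$ converges in $C^{1,\alpha}_{loc}(\overline\Omega\setminus\mathcal C)$ to the map given by $(w,t)=(e^{i\phi_\star},0)$.

(c) As $\xi\to0$,

$$\frac1{2\pi}E_\xi(Q_\xi)=\pi L+\pi\ln L+\gamma+\pi\Big(1+\ln\frac{\sqrt3}4\Big)+\mathcal W(\phi_\star)+o(1).$$

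(d) For small $\xi$, the largest eigenvalue of $Q_\xi$ is simple except on exactly one circle. This circle lies in the equatorial plane and has radius

$$e^{a_\xi}=1+\frac{1+o(1)}{\ln(1/\xi)} .$$

Moreover $w_\xi(a_\xi+\varepsilon\,\cdot)\to V$ in $C^1_{loc}(\mathbb C)$, and $|t_\xi|\le C\xi^2$ in $N$.

For an arbitrary perturbation $P\in C_c^\infty(\Omega;\mathcal S_0)$, we have $E_\xi(Q_\xi+sP)=E_\xi(Q_\xi)+s^2\mathcal Q(P)+O(s^3)$, where

$$\mathcal Q(P)=\int_\Omega|\nabla P|^2+\frac1{2\xi^2}D^2f(Q_\xi)[P,P].$$

Let $\mathcal L_\xi=-\Delta+\frac1{2\xi^2}D^2f(Q_\xi)$ be the associated Dirichlet operator in $L^2(\Omega;\mathcal S_0)$.

**Theorem B.** There is $\xi_0>0$ such that, for $\xi<\xi_0$, every $Q_\xi$ is unstable and $\mathcal Q$ has Morse index exactly one. The unique negative eigenvalue $\lambda_\xi$ of $\mathcal L_\xi$ satisfies

$$\lambda_\xi\to-1\qquad(\xi\to0).$$

Its normalized eigenfunction is rotationally equivariant and odd under $S$. Up to sign, it differs by $o(1)$ in $L^2(\Omega)$ from the normalization of $\mathbf 1_N\,R_\varphi(\partial_yq_\xi)R_\varphi^t$.

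Thus the only unstable direction slides the ring towards a pole. The threshold $\xi_0$ is not explicit and the large parameter is only $\ln(1/\xi)$, so there is no conflict with stability at the values simulated in [1]. Uniqueness of $Q_\xi$ for fixed $\xi$ is not claimed.

Three ideas are borrowed.

- The symmetrization in Lemma 3.1 follows Sandier and Shafrir [17]. It leads to the three-component form used as an ansatz in [11, 19].
- For these coefficients of $f$, the planar half-degree defect reduces to a Ginzburg–Landau vortex; see [12].
- The use of a Jacobi field generated by rotations to find an unstable direction is classical in minimal surface theory.

## 2. Quoted results

Constants $c,C>0$ do not depend on $\xi$. Except in Lemma 3.1, $\xi$ is small, and we often omit it as an index. For complex numbers, $v\cdot v'=\operatorname{Re}(v\overline{v'})$.

The map $Q_\xi$ is smooth in $\overline\Omega$, solves $2\xi^2\Delta Q=Df(Q)$, and satisfies $|Q|+\xi|\nabla Q|\le C$; see [1]. Here $Df$ is the gradient in $\mathcal S_0$. Put

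$$G(u;A)=\int_A\tfrac12|\nabla u|^2+\frac{(1-|u|^2)^2}{4\varepsilon^2}\,dx\,dy .$$

**(F1) Small-energy estimate** ([9]; for $Q$-tensors, [14]). There is $\eta_1>0$ with the following property. If $\ell\ge1$, $B(X,2\ell)\subset\Omega$ and $E_\xi(Q_\xi;B(X,2\ell))\le\eta_1\ell$, then the energy density on $B(X,\ell)$ is at most $C\ell^{-3}E_\xi(Q_\xi;B(X,2\ell))$.

**(F2) Vortex balls and Jacobians** ([16, Theorems 4.1 and 6.1]). Let $u$ be a Lipschitz map on a fixed disc $B$ with $G(u;B)\le C\ln\frac1\varepsilon$, and let $\varepsilon^{1/4}<\ell<1$. Put $B'=\{z\in B:\operatorname{dist}(z,\partial B)>\varepsilon\}$. For small $\varepsilon$, finitely many disjoint closed discs of total radius $\ell$ cover $B'\cap\{||u|-1|\ge\varepsilon^{1/8}\}$. Let $z_i$ be their centres and $d_i$ the degrees on their boundaries, with $d_i=0$ for discs not contained in $B'$. Then

$$G(u;B)\ge\pi\sum|d_i|\Big(\ln\frac\ell\varepsilon-C\Big),\qquad 
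\Big\|\det\nabla u-\pi\sum d_i\delta_{z_i}\Big\|_{(C_0^{0,1})^*}\le C\ell\ln\frac1\varepsilon .$$

**(F3) Sharp lower bound** ([3]; see also [13]). On the unit disc, suppose $G(u_\varepsilon)\le C\ln\frac1\varepsilon$ and $\det\nabla u_\varepsilon\to\pi\delta_0$ in $(C_0^{0,1})^*$. Then $G(u_\varepsilon)\ge\pi\ln\frac1\varepsilon+\gamma-o(1)$.

**(F4) Entire solutions** ([8, 15]). Suppose $\Delta v+(1-|v|^2)v=0$ in $\mathbb C$ and $\int(1-|v|^2)^2\le2\pi$. Then either $v$ is a unimodular constant, or the integral equals $2\pi$ and $v$ is $V$ or $\overline V$ up to a translation and a constant phase.

The zero of $V$ is nondegenerate and $|V|<1$. At infinity, $1-|V|=O(|z|^{-2})$ and $\nabla|V|=O(|z|^{-3})$.

**(F5) Nondegeneracy** ([10]). Consider the maps $v$ with $\int|\nabla v|^2+(1-|V|^2)|v|^2+(V\cdot v)^2<\infty$. On this space the form

$$\int_{\mathbb C}|\nabla v|^2-(1-|V|^2)|v|^2+2(V\cdot v)^2$$

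is nonnegative, and it vanishes exactly on the real span of $\partial_1V$ and $\partial_2V$.

## 3. Reduction and a priori estimates

Let $A_k$ be the matrix of $e_k\times\cdot$, and put

$$\mathcal Jq=[A_3,q],\qquad \mathcal D=\rho^{-1}\operatorname{div}(\rho\nabla\,\cdot),\qquad \kappa=e^{2x}\varepsilon^{-2}.$$

For equivariant maps,

$$\widetilde E:=\frac1{2\pi}E_\xi=\int_\Sigma\Big(|\nabla q|^2+\frac{|\mathcal Jq|^2}{\cos^2y}+\frac{e^{2x}}{\xi^2}f(q)\Big)\rho\,dx\,dy .$$

The vertical axis has zero capacity. Hence a bounded $q$ of finite reduced energy defines an $H^1_{loc}$ map across the axis.

**Lemma 3.1.** The map $q_\xi$ is planar. Moreover $w_2>0$ in $\Sigma\cap\{y>0\}$, and $1-w_1-3t>0$ in $\Sigma$.

*Proof.* Put $p=q_{33}$, $g_1=q_{13}+iq_{23}$ and $g_2=\frac12(q_{11}-q_{22})+iq_{12}$. Then

$$|q|^2=\tfrac32p^2+2|g_1|^2+2|g_2|^2,\qquad |\mathcal Jq|^2=2|g_1|^2+8|g_2|^2,$$

$$\tfrac13\operatorname{tr}q^3=\tfrac14p^3-p|g_2|^2+\tfrac12p|g_1|^2+\operatorname{Re}(g_1^2\overline{g_2}).$$

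The function $g_1$ is odd in $y$, and $p,g_2$ are even. On $x=0$ we have $g_1=\sin y\cos y$ and $g_2=\frac12\cos^2y$.

Replace $(g_1,g_2)$ by $(\hat g_1,\hat g_2)=(\operatorname{sgn}(y)|g_1|,\,|g_2|)$. This preserves $\mathcal H_{sym}$ and increases no term of the energy, so the new map is also a minimizer. Its equations have the form

$$-\mathcal D\hat g_1+c_1\hat g_1=0,\qquad -\mathcal D\hat g_2+c_2\hat g_2=\kappa\hat g_1^2,$$

with $c_1,c_2$ locally bounded. The strong maximum principle gives $\hat g_1>0$ for $y>0$ and $\hat g_2>0$ in $\Sigma$.

Equality of the energies forces $|\nabla g_k|=|\nabla|g_k||$. So $g_1$ has constant phase in $\{y>0\}$ and $g_2$ has constant phase in $\Sigma$. The boundary values give $g_k=\hat g_k$. Finally, $w_2=2g_1$ and $1-w_1-3t=4g_2$. ∎

This proves Theorem A(a).

With $u=Q+\frac13I$ one has $f(Q)=\frac32|u^2-u|^2$. For planar $q$, the eigenvalues of $u$ are $\frac12(1-t\pm|w|)$ and $t$. Therefore

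$$\widetilde E=\int_\Sigma\Big(\tfrac12|\nabla w|^2+\tfrac\kappa4(1-|w|^2)^2+\tfrac32|\nabla t|^2+\kappa ht^2+\frac{|w-1+3t|^2}{2\cos^2y}\Big)\rho,\tag{3.1}$$

where $h=\frac32+\frac32|w|^2-4t+\frac94t^2$.

For the minimizer, $h\ge\frac{20}{63}$. Indeed, $h\ge\frac5{12}$ if $t\le\frac13$. If $t>\frac13$, Lemma 3.1 gives $|w|\ge3t-1$, so $h\ge3-13t+\frac{63}4t^2\ge\frac{20}{63}$.

The Euler–Lagrange equations are

$$\mathcal Dw+\kappa(1-|w|^2)w=g:=\frac{w-1+3t}{\cos^2y}+3\kappa t^2w,\tag{3.2}$$

$$\mathcal Dt=\kappa\big(|w|^2+(1-t)(1-3t)\big)t+\frac{w_1-1+3t}{\cos^2y}.\tag{3.3}$$

Also $w(\bar\zeta)=\overline{w(\zeta)}$, and $(w,t)=(-e^{-2iy},0)$ on $x=0$.

Write $d=\operatorname{dist}(Q_\xi,\mathcal U)$.

**Lemma 3.2.** There is $\eta_0>0$ such that, if $d\le\eta_0$ and $|\nabla Q_\xi|\le\Lambda$ in $\Omega\cap B(X,\ell)$, then

$$\xi^{-2}d(X)\le C(\Lambda^2+\xi^2\ell^{-4}).$$

*Proof.* Let $Z=u^2-u$. Near $\mathcal U$, the quantities $|Z|$, $|Df|$ and $d$ are comparable. Since $Df:H=3Z:(uH+Hu-H)$ for $H\in\mathcal S_0$,

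$$Z:\Delta Z=\frac{|Df|^2}{6\xi^2}+2Z:\sum_k(\partial_kQ)^2 .$$

Thus $\Delta|Z|\ge c\xi^{-2}|Z|-2\Lambda^2$ where $Z\ne0$, and $Z=0$ on $\partial\Omega$. For small $c'>0$, compare $|Z|$ with the supersolution

$$X'\mapsto C\xi^2\Lambda^2+Ce^{-c'\ell/\xi}\sum_k\cosh\big(2c'(X'_k-X_k)/\xi\big).$$

Evaluate at $X$ and use $e^{-c'\ell/\xi}\le C(\xi/\ell)^4$. ∎

By Theorem 0 and Lemma 3.2, on each compact set $K\subset\overline\Omega\setminus\mathcal C$,

$$\xi^{-2}d+|\nabla Q_\xi|+|\Delta Q_\xi|\le C_K .\tag{3.4}$$

In particular $Q_\xi$ is bounded in $H^2_{loc}(\overline\Omega\setminus\mathcal C)$.

Next apply (F1) and Lemma 3.2 with $\ell=|X|/4$. For $s=|X|$ larger than a fixed constant, they give

$$|\nabla Q_\xi|^2+\xi^{-2}d\le Cs^{-3}\Big(E_\xi(Q_\xi;\{s/2<|\cdot|<2s\})+s^{-1}\Big).\tag{3.5}$$

Integration yields $|Q_\xi-Q_\infty|\le Cs^{-1/2}$.

Now let $Q_\star$ be any subsequential limit. By Lemma 3.1 it has $t=0$, $|w_\star|=1$, and $\operatorname{Im}w_\star\ge0$ for $y>0$. On $y=0$, $w_\star$ is real, continuous and tends to $1$ at infinity, so it equals $1$. Hence $w_\star=e^{i\phi_\star}$ with $\phi_\star\in\mathcal A$.

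We may take $n=R_\varphi(\sin\frac{\phi_\star}2,0,\cos\frac{\phi_\star}2)$. Then $n_3\ge0$, $-\Delta n_3=|\nabla n|^2n_3$, and $n_3=|\sin y|$ on $\partial\Omega$. Consequently

$$n_3>0\quad\text{in }\overline\Omega\setminus\mathcal C.\tag{3.6}$$

## 4. The energy expansion

Put $K_\xi=\pi\ln\frac1\varepsilon+\pi\ln L+\gamma+\pi(1-\ln2)$. Theorem A(c) says that $\widetilde E(Q_\xi)=K_\xi+\min_{\mathcal A}\mathcal W+o(1)$.

### 4.1 Upper bound

Let $\phi\in\mathcal A$. In $N$ write $\phi=\phi_0+\vartheta$, where $\phi_0=2\arg\zeta-2y$. Then $\vartheta=0$ on $x=0$, so $\int_{N\setminus N_\delta}\nabla\arg\zeta\cdot\nabla\vartheta=0$. The field $\mathbf b=\rho\nabla\phi_0-2\nabla\arg\zeta$ is bounded, and

$$F(\phi;N\setminus N_\delta)-2\pi\ln\frac1\delta=c_\delta+\int_{N\setminus N_\delta}\Big(\frac\rho2|\nabla\vartheta|^2+\mathbf b\cdot\nabla\vartheta+\rho\,\frac{1-\cos\phi}{\cos^2y}\Big).$$

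Here $c_\delta$ is independent of $\phi$ and converges as $\delta\to0$. So $\mathcal W(\phi)$ exists, is finite exactly when $\vartheta\in H^1(N)$, and depends continuously on $\vartheta\in H^1(N)$.

**Proposition 4.1.** For every $\phi\in\mathcal A$, $\ \limsup\,(\widetilde E(Q_\xi)-K_\xi)\le\mathcal W(\phi)$.

*Proof.* Assume $\mathcal W(\phi)<\infty$. By Hardy's inequality, cutting $\vartheta$ off near $0$ changes it arbitrarily little in $H^1$. We may therefore assume $\phi=\phi_0$ near $0$. Take $\delta$ so small that this holds in $N_{2\delta}$.

Let $\sigma=1/L$, $\varrho=L^{-2}$ and $\Theta=\arg(\zeta^2-\sigma^2)$. Define a competitor with $t=0$. In $N_\delta$ set

$$w=\min\Big\{1,\frac{|V|(|\zeta-\sigma|/\varepsilon)}{|V|(\varrho/\varepsilon)}\Big\}\,e^{i(\Theta-2y)} .$$

Outside $N_\delta$ set $w=\exp i\big(\phi+\chi\operatorname{Arg}(1-\sigma^2/\zeta^2)\big)$. Here $\chi$ is a radial cutoff, equal to $1$ for $|\zeta|\le\delta$ and to $0$ for $|\zeta|\ge2\delta$. This defines an element of $\mathcal H_{sym}$. Its energy outside $N_\delta$ tends to $F(\phi;\Sigma\setminus N_\delta)$.

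In $B(\sigma,\varrho)$, the competitor is $V((\zeta-\sigma)/\varepsilon)$ times a constant $1+O(\varepsilon^2/\varrho^2)$ and a phase factor with gradient $O(1/\sigma)$. Since $\varrho/\sigma\to0$ and the potential term is bounded, its energy there is

$$(1+\sigma+O(\varrho))\Big(\pi\ln\frac\varrho\varepsilon+\gamma+o(1)\Big)=\pi\ln\frac\varrho\varepsilon+\gamma+\pi+o(1).$$

In $N_\delta\setminus B(\sigma,\varrho)$ we have $|\nabla\Theta|\le2/|\zeta-\sigma|$ and $|\rho-1|\le C(\sigma+|\zeta-\sigma|)$. The energy there is thus at most $\frac12\int|\nabla\Theta|^2+C\delta+o(1)$.

The map $\zeta\mapsto\zeta^2-\sigma^2$ sends this region conformally and injectively into the annulus with radii $\varrho(2\sigma-\varrho)$ and $\delta^2+\sigma^2$. Hence

$$\frac12\int|\nabla\Theta|^2\le\pi\ln\frac{\delta^2}{2\sigma\varrho}+o(1).$$

The total is at most $K_\xi+F(\phi;\Sigma\setminus N_\delta)-2\pi\ln\frac1\delta+C\delta+o(1)$. Let $\xi\to0$ and then $\delta\to0$. ∎

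### 4.2 Lower bound

Work along a sequence with $Q_\xi\to Q_\star$.

*Step 1: the vortex.* Extend $w$ to $B(0,\frac12)$ by $w=-e^{-2iy}$ for $x<0$. Since $\rho\ge\cos\frac12$ in $N$, Theorem 0 and (3.1) give $G(w;B(0,\frac12))\le\frac32\pi L$. Apply (F2) with $\ell=L^{-8}$. It gives $\sum|d_i|\le1$.

The extended limit $w_\star$ has degree one around $0$, and $w\to w_\star$ locally uniformly away from $0$. So exactly one disc has nonzero degree, that degree is $1$, and its centre $z_0$ tends to $0$.

The Jacobian of $w$ is even in $y$ and vanishes for $x<0$. The Jacobian estimate therefore puts $z_0$ within $CL^{-7}$ of a real number $\sigma\ge0$.

Fix $k\in\{1,2,3\}$ and set $\varrho=kL^{-2}$. After rescaling $B(\sigma,\varrho)$ to the unit disc, the Jacobian converges to $\pi\delta_0$. By (F3),

$$\mathcal X_k:=G(w;B(\sigma,\varrho))-\pi\ln\frac\varrho\varepsilon-\gamma\ge-o(1).$$

On this disc $\rho\ge1+\sigma-2\varrho$, and its part in $\{x<0\}$ carries energy $O(\varrho^2)$. Hence the first two terms of (3.1), integrated over $\Sigma\cap B(\sigma,\varrho)$, are at least

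$$\pi\ln\frac\varrho\varepsilon+\gamma+\mathcal X_k+(1-o(1))\pi\sigma L-o(1).\tag{4.1}$$

*Step 2: the surrounding region.* Fix a small $\delta$ and let $\varrho(2\sigma+\varrho)<\tau<\delta^2-\sigma^2$. Let $O_\tau$ be the component of $\{|\zeta^2-\sigma^2|<\tau\}$ containing $\sigma$. Then $B(\sigma,\varrho)\subset O_\tau\subset B(0,\delta)$, and $|y|\le\sqrt\tau$ on $\partial O_\tau$.

Except for $\tau$ in a set of measure $O(L^{-8})$, the curve $\partial O_\tau$ misses the vortex discs. Then $|w|\ge1-\varepsilon^{1/8}$ on it and $w$ has degree one. Its part in $\{x<0\}$ changes the phase by $O(\sqrt\tau)$. So along its part in $\{x>0\}$ the phase changes by $2\pi+O(\sqrt\tau)$, and on that part $\rho\ge1-\tau$.

The conformal map $\zeta\mapsto\zeta^2-\sigma^2$ sends that part onto the circle of radius $\tau$, with at most one point removed. Apply Cauchy–Schwarz on each such circle. The exceptional values of $\tau$ cost $O(L^{-8}/\varrho^2)=o(1)$, so

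$$\frac12\int_{N_\delta\setminus B(\sigma,\varrho)}|\nabla w|^2\rho\ \ge\ \pi\ln\frac{\delta^2}{\varrho(2\sigma+\varrho)}-C\delta-o(1).\tag{4.2}$$

*Step 3: summation.* Put $s=L(\sigma+\varrho/2)$ and

$$\mathcal R_\delta=\int_{N_\delta}\kappa ht^2\rho+\int_{N_\delta\setminus B(\sigma,\varrho)}\tfrac\kappa4(1-|w|^2)^2\rho .$$

Add (4.1) and (4.2), and use the $C^1_{loc}$ convergence away from $0$. For each fixed $x_1>1$ we obtain

$$\begin{aligned}\widetilde E(Q_\xi)-K_\xi\ \ge\ &F(\phi_\star;\{|\zeta|>\delta,\ x<x_1\})-2\pi\ln\tfrac1\delta-C\delta-o(1)\\
&+\mathcal X_k+\pi\big((1-o(1))s-1-\ln s\big)+\mathcal R_\delta+\widetilde E(Q_\xi;\{x>x_1\}).\end{aligned}$$

Each of the four terms on the second line is at least $-o(1)$. Let $\xi\to0$, then $x_1\to\infty$ and $\delta\to0$. This gives $\liminf(\widetilde E(Q_\xi)-K_\xi)\ge\mathcal W(\phi_\star)$, so $\mathcal W(\phi_\star)<\infty$ by Theorem 0.

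By Proposition 4.1, $\phi_\star$ minimizes $\mathcal W$ and $\widetilde E(Q_\xi)-K_\xi\to\mathcal W(\phi_\star)$. The four remainders must then vanish in the limit:

$$\mathcal X_k\to0,\qquad \sigma L\to1,\qquad \lim_{\delta\to0}\limsup_{\xi\to0}\mathcal R_\delta=0,\tag{4.3}$$

$$\lim_{s\to\infty}\limsup_{\xi\to0}E_\xi(Q_\xi;\{|X|>s\})=0.\tag{4.4}$$

### 4.3 Uniqueness of the limit

Let $\phi_1=\phi_\star$ and let $\phi_2$ be any minimizer of $\mathcal W$. Define $\phi\in\mathcal A$ by $\cos\phi=\frac12(\cos\phi_1+\cos\phi_2)$.

In $\{y>0\}$ put $c_k=\cos\frac{\phi_k}2$. Then $c_1>0$ by (3.6), and $\cos\frac\phi2=\sqrt{(c_1^2+c_2^2)/2}$. Hence

$$\big|\nabla\cos\tfrac\phi2\big|^2=\tfrac12\big(|\nabla c_1|^2+|\nabla c_2|^2\big)-\frac{|c_1\nabla c_2-c_2\nabla c_1|^2}{2(c_1^2+c_2^2)} .$$

Likewise $|\nabla\sin\frac\phi2|^2$ is at most the average of the $|\nabla\sin\frac{\phi_k}2|^2$. The zeroth-order term of $F$ is affine in $\cos\phi$.

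Thus $\mathcal W(\phi)<\min\mathcal W$ unless $c_2/c_1$ is constant. That constant is $1$ by the boundary condition, so $\phi_2=\phi_1$. Since the initial sequence was arbitrary, Theorem A(b) and (c) follow. ∎

## 5. The core

Combine $|\nabla q|\le C/\varepsilon$, the last limit in (4.3), and the uniform convergence away from $0$. They give

$$t\to0\ \text{ uniformly in }N,\qquad |w|\to1\ \text{ uniformly in }N\setminus B(\sigma,L^{-2}).\tag{5.1}$$

Indeed, a fixed deviation at points tending to $0$ would persist on a set of area $c\varepsilon^2$. It would then give a positive lower bound for $\limsup\mathcal R_\delta$ independent of $\delta$.

At an interior maximum of $|t|$ in $N$, equation (3.3) now gives $\kappa|t|\le C$. On $\partial N$ the same bound follows from (3.4) and the boundary condition. Using (3.3) again and elliptic estimates, we get

$$|t|\le C\varepsilon^2,\qquad |\nabla t|+|g|\le C\qquad\text{in }N.\tag{5.2}$$

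**Lemma 5.1.** The map $w$ has exactly one zero $a=a_\xi$ in $N$. It is real, $aL\to1$, and $w(a+\varepsilon\,\cdot)\to V$ in $C^1_{loc}$. Moreover,

$$\lim_{M\to\infty}\limsup_{\xi\to0}\ \sup_{N\setminus B(a,M\varepsilon)}\big(||w|-1|+\varepsilon|\nabla w|\big)=0.\tag{5.3}$$

*Proof.* Since $\mathcal X_2,\mathcal X_3\to0$, the annulus $2L^{-2}<|\zeta-\sigma|<3L^{-2}$ has $G$-energy $\pi\ln\frac32+o(1)$. So for some radius $\varrho$ in this range, the integral of the density of $G$ over $\partial B(\sigma,\varrho)$ is at most $(\pi+o(1))/\varrho$.

By (5.2), $\Delta w+\kappa(1-|w|^2)w=O(1+|\nabla w|)$. Multiply by $(\zeta-\sigma)\cdot\nabla w$ and integrate over $B=B(\sigma,\varrho)\subset N$:

$$\int_B\operatorname{div}\big(\kappa(\zeta-\sigma)\big)\frac{(1-|w|^2)^2}4=\varrho\int_{\partial B}\Big(\frac\kappa4(1-|w|^2)^2+\frac12|\nabla w|^2-|\partial_\nu w|^2\Big)+O(\varrho L).$$

Therefore

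$$\varepsilon^{-2}\int_B(1-|w|^2)^2\le2\pi+o(1).\tag{5.4}$$

On $y=0$, $w$ is real, equals $-1$ at $0$, and is close to $1$ at $\frac12$. So it has a real zero $a$, and $|a-\sigma|\le L^{-2}$ by (5.1).

Blow-ups at scale $\varepsilon$ around points of $B(\sigma,L^{-2})$ subconverge in $C^1_{loc}$ to solutions covered by (F4). The limit at $a$ is a vortex, and it exhausts the bound (5.4). Together with (5.1), this shows that $|w|\to1$ along every sequence of points of $N$ whose distance to $a$ is much larger than $\varepsilon$.

A blow-up limit at such points, on a plane or half-plane, is unimodular and harmonic, hence constant. The convergence is in $C^1$ up to the boundary, so (5.3) follows.

By (5.3) and the nondegeneracy of the zero of $V$, the point $a$ is the only zero. Thus $w<0$ on $(0,a)$ and $w>0$ on $(a,\frac12)$. Since also $w_2>0$ for $y>0$, the blow-up limit at $a$ is $V$ itself. ∎

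In $N$, the largest eigenvalue $\frac12(1-t+|w|)$ of $u$ is simple exactly when $w\neq0$. Outside $N$, $d\to0$ uniformly by (3.4) and (3.5). This completes the proof of Theorem A.

For Theorem B we need two more estimates. Put $r=|\zeta-a|+\varepsilon$. Using (5.3), fix $M\geq1$ so that

$$|w|\ge\tfrac9{10},\qquad \varepsilon|\nabla w|\le\tfrac1{10}\qquad\text{in }N\setminus B(a,M\varepsilon/2).\tag{5.5}$$

**Lemma 5.2.** In $N$ we have $|\nabla w|\le C/r$ and $\xi^{-2}d\le C/r^2$. In particular, $\kappa\,|1-|w|^2|\le C/r^2$.

*Proof.* Suppose that $\max_{\overline N}r|\nabla w|\to\infty$ along a sequence, and let $\zeta_\xi$ be maximum points. Then $\zeta_\xi\to0$. Put $r_0=r(\zeta_\xi)$ and $\ell=1/|\nabla w(\zeta_\xi)|$. The bound $|\nabla w|\le C/\varepsilon$ and (5.3) give $\varepsilon\ll\ell\ll r_0$.

On $\Sigma\cap B(\zeta_\xi,r_0/2)$ we have $|\nabla w|\le2/\ell$ and $d\to0$. By Lemma 3.2, the maps $w(\zeta_\xi+\ell\,\cdot)$ have locally bounded Laplacians. They subconverge in $C^1_{loc}$, up to the boundary, to a map $e^{i\psi}$ on a plane or half-plane, with $|\nabla\psi(0)|=1$. In the half-plane case $\psi$ is constant on the boundary.

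Since $\operatorname{div}(\rho\,iw\cdot\nabla w)=\rho\,iw\cdot g=O(1)$, the function $\psi$ is harmonic. By Lemma 3.1, its domain is cut by at most one line into convex pieces on which $\sin\psi$ does not change sign. So $\psi$ is bounded, hence constant, a contradiction.

For large $r/\varepsilon$, the bound on $d$ follows from Lemma 3.2 with $\ell=cr$. For bounded $r/\varepsilon$ it is trivial. ∎

For $0<\eta\le\frac12$, let $\mathcal G_\eta=\{\zeta\in\mathbb C:\min(x,y)\ge\eta r\}$.

**Lemma 5.3.** We have $1+w_1>0$ in $N$. On $\mathcal G_\eta\cap N_{1/16}$, each of $w_2$, $1+w_1$ and $1-w_1-3t$ is at least some $c_\eta>0$, provided $\xi$ is small.

*Proof.* By (3.6) and the boundary condition, $w_1\ge-1$ on $\partial N$. At an interior minimum with $w_1\le-1$, equation (3.2) and Lemma 3.1 would give

$$0\le\mathcal Dw_1=\kappa(|w|^2-1+3t^2)w_1-\frac{1-w_1-3t}{\cos^2y}<0 .$$

This proves the first claim.

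Let $\zeta\in\mathcal G_\eta\cap N_{1/16}$ and $s=\max(r(\zeta),M\varepsilon)$. Along the arc of $\partial B(a,s)$ in the first quadrant, $w_1$ changes sign. By (5.5), some point $\zeta'$ of this arc has $w_2\ge\frac9{10}$.

On the sides of the quadrant within $B(0,\frac14)$ we have $w_2\le\frac12$. By Lemma 5.2, $\zeta'$ is therefore at distance at least $cs$ from these sides. The segment $[\zeta,\zeta']$ has length at most $2s$ and stays at distance at least $c_\eta s$ from them.

The positive function $w_2$ solves $\mathcal Dw_2=O(r^{-2})w_2$, and $r\ge y$. A Harnack chain along the segment gives $w_2(\zeta)\ge c_\eta$. The other two bounds follow because $|w|\le1+o(1)$ and $t=o(1)$. ∎

## 6. The linearized operator near the ring

A field $p$ on $\Sigma$ is called *even* or *odd* if $p(\bar\zeta)=\pm Sp(\zeta)S$. The *sector* $(m,\pm)$ consists of the perturbations

$$P=R_\varphi(\alpha\cos m\varphi+\beta\sin m\varphi)R_\varphi^t\quad(m\ge1),\qquad P=R_\varphi(\alpha+\beta)R_\varphi^t\quad(m=0),$$

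where $\alpha(\zeta)$ is planar, $\beta(\zeta)$ is transverse, and both have parity $\pm$.

By Lemma 3.1, $Q_\xi$ is also equivariant under $X_2\mapsto-X_2$. Fourier expansion therefore splits every perturbation into these sectors and, for $m\ge1$, their copies rotated by $\pi/(2m)$. This splitting preserves $C_c^\infty$. It is orthogonal for $\mathcal Q$ and for every radially weighted $L^2$ product.

Define

$$\mathsf H=-\mathcal D-\frac{\mathcal J^2}{\cos^2y}+\frac{e^{2x}}{2\xi^2}D^2f(q).$$

This operator preserves planar fields, transverse fields and parity. The skew operator $\mathcal J$ has norm $2$ and exchanges planar and transverse matrices. In a sector, the planar and transverse coefficients of $e^{2x}\mathcal L_\xi P$ are

$$\mathsf H\alpha+\frac{m^2\alpha-2m\mathcal J\beta}{\cos^2y},\qquad \mathsf H\beta+\frac{m^2\beta+2m\mathcal J\alpha}{\cos^2y}.\tag{6.1}$$

For fields on $\Sigma$, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\rho\,dx\,dy)$. Minimality of $Q_\xi$ gives

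$$\mathsf H\ge0\quad\text{on even fields}.\tag{6.2}$$

### 6.1 The unstable direction

The equation and the boundary condition on the sphere are invariant under all rotations. Hence

$$J=[A_2,Q_\xi]-(A_2X)\cdot\nabla Q_\xi$$

satisfies $\mathcal L_\xi J=0$ and vanishes on $\partial\Omega$. Since $R_\varphi^tA_2R_\varphi=\cos\varphi\,A_2+\sin\varphi\,A_1$, the field $J$ lies in the sector $(1,-)$. Its planar and transverse coefficients are

$$U=[A_2,q]+\partial_yq,\qquad U'=[A_1,q]+\tan y\,\mathcal Jq .$$

Note that $U'$ contains no derivative of $q$.

**Lemma 6.1.** Let $\chi$ be a fixed smooth radial cutoff, supported in $|\zeta|<\frac12$ and equal to $1$ near $0$. Then

$$\|\chi U\|\to\infty,\qquad \|(\mathsf H+1)(\chi U)\|\le C .$$

*Proof.* The first claim follows from Lemma 5.1 and Fatou's lemma, because $\partial_2V\notin L^2(\mathbb C)$. By (6.1) with $m=1$,

$$(\mathsf H+1)(\chi U)=-\chi\tan^2y\;U+\frac{2\chi\mathcal JU'}{\cos^2y}-2\nabla\chi\cdot\nabla U-U\,\mathcal D\chi .$$

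The first term is bounded because $|U|\le C/r\le C/|y|$. The second is bounded. The last two are bounded in $L^2$ by (3.4). ∎

The field $R_\varphi(\chi U)R_\varphi^t$ belongs to $H^1_0(\Omega)$ and to the sector $(0,-)$. Since $U$ is bounded away from $\zeta=0$, its normalized $L^2$ mass concentrates on $\mathcal C$. Lemma 6.1 thus gives

$$\frac{\mathcal Q\big(R_\varphi(\chi U)R_\varphi^t\big)}{\int_\Omega|\chi U|^2\,dX}\longrightarrow-1.\tag{6.3}$$

**This already proves instability.** The rest of the paper shows that there is no other unstable direction and that the value $-1$ is sharp.

### 6.2 Planar perturbations

**Lemma 6.2.** There is $\delta\in(0,\frac1{16}]$ such that, for small $\xi$, the Dirichlet operator $\mathsf H$ on odd planar fields in $N_\delta$ has first eigenvalue $-1+o(1)$ and second eigenvalue at least $1$.

*Proof.* Lemma 6.1 provides an eigenvalue $-1+o(1)$. So it suffices to bound the second eigenvalue.

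*Step 1: an identity.* Represent $\alpha$ by the variation $(v,\tau)$ of $(w,t)$. Oddness gives $v(\bar\zeta)=-\overline{v(\zeta)}$. By (3.1), (5.2) and $h\ge\frac{20}{63}$,

$$\langle\mathsf H\alpha,\alpha\rangle\ge\frac12\int\mathsf e(v)\rho+c\varepsilon^{-2}\|\tau\|^2-C\|\alpha\|^2,\tag{6.4}$$

where $\mathsf e(v)=|\nabla v|^2-\kappa(1-|w|^2)|v|^2+2\kappa(w\cdot v)^2$.

Away from $a$, write $v=w(\mu+i\psi)$ with $\mu,\psi$ real, and put $j=iw\cdot\nabla w$. Equation (3.2) gives

$$\mathsf e(v)=\mathsf p+\rho^{-1}\operatorname{div}(\rho Y)-(\mu^2+\psi^2)\,w\cdot g+2\mu\psi\,iw\cdot g,\tag{6.5}$$

where

$$\mathsf p=|w|^2(|\nabla\mu|^2+|\nabla\psi|^2)+4\mu\,j\cdot\nabla\psi+2\kappa|w|^4\mu^2,\qquad Y=\tfrac12(\mu^2+\psi^2)\nabla|w|^2-2\mu\psi j .$$

Let $D=B(a,M\varepsilon)$, with outer normal $\nu$. For $v\in H^1(N)$ define

$$\mathcal B(v)=\int_D\mathsf e(v)\rho-\int_{\partial D}\rho\,Y\cdot\nu+\int_{N\setminus D}\mathsf p\,\rho,$$

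$$\mathcal N(v)^2=\int_D\big(|\nabla v|^2+\varepsilon^{-2}|v|^2\big)+\int_{N\setminus D}\big(|\nabla\mu|^2+|\nabla\psi|^2+\varepsilon^{-2}\mu^2\big).$$

By (5.5), $\mathsf p\ge c(|\nabla\mu|^2+|\nabla\psi|^2+\varepsilon^{-2}\mu^2)$ outside $D$. Integration by parts gives

$$\int_N\mathsf e(v)\rho=\mathcal B(v)+O(\|v\|^2)\quad(v\in H_0^1),\qquad \mathcal B(v,iw)=-\int_D(v\cdot ig)\,\rho\quad(v\in H^1).\tag{6.6}$$

Here $\mathcal B(\cdot,\cdot)$ is the associated bilinear form.

*Step 2: coercivity.* We claim that $\mathcal B(v)\ge c\,\mathcal N(v)^2$ whenever $v(a+\varepsilon\,\cdot)$ is orthogonal in $L^2(B(0,M))$ to $iV$, $\partial_1V$ and $\partial_2V$.

Otherwise there are $\xi\to0$ and such maps with $\mathcal N=1$ and $\limsup\mathcal B\le0$. After rescaling they subconverge weakly in $H^1_{loc}(\mathbb C)$ to a map $v$ satisfying the same orthogonality conditions. Let $\mathcal B_V,\mathcal N_V$ be the corresponding forms on $\mathbb C$, with $w=V$, $\rho=\kappa=\varepsilon=1$ and $g=0$.

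The only terms of $\mathcal B$ that can be negative are zeroth-order integrals over $D$ and $\partial D$. These converge by compactness of the embedding and of the trace. Hence $v\neq0$, $\mathcal N_V(v)<\infty$ and $\mathcal B_V(v)\le0$.

Let $v^0$ be the average over $\theta$ of $e^{-i\theta}v(e^{i\theta}\cdot)$, and put $v^1=v-v^0$. By rotation invariance, $\mathcal B_V(v)=\mathcal B_V(v^0)+\mathcal B_V(v^1)$.

For $v^0$, the functions $\mu,\psi$ are radial, so $j\cdot\nabla\psi=0$. The flux of $Y$ through $|z|=s$ is $O(|v^0(s)|^2)$. It tends to zero along a sequence $s\to0$, since $|v^0|/|z|\le|\nabla v^0|\in L^2_{loc}$. So (6.5) gives $\mathcal B_V(v^0)=\int_{\mathbb C}\mathsf p\ge0$, with equality only if $v^0\in\mathbb R\,iV$.

For $v^1$, Wirtinger's inequality gives $\int_{|z|>M}\psi^2/|z|^2<\infty$. Thus $v^1$ belongs to the space in (F5), and $Y$ is integrable at infinity. By (6.5), $\mathcal B_V(v^1)$ equals the form in (F5).

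It follows that $v$ lies in the span of $iV,\partial_1V,\partial_2V$. The orthogonality conditions force $v=0$, a contradiction.

*Step 3: the gap.* Let $v\in H_0^1(N_\delta)$ be odd, and extend it by zero. Choose the real number $k=k(v)$ so that $v'=v-k\,iw$ satisfies the orthogonality condition for $iV$. Then $|k|\le C\varepsilon^{-1}\|v\|_{L^2(D)}$, and (6.6) gives $|\mathcal B(v)-\mathcal B(v')|\le C\|v\|^2$.

The condition for $\partial_1V$ holds for $v'$ by parity. Impose the condition for $\partial_2V$; this is one linear constraint on $v$. Step 2 then yields

$$\int\mathsf e(v)\rho\ge c\,\mathcal N(v')^2-C\|v\|^2 .$$

Let $\chi_D$ vanish on $B(a,M\varepsilon/2)$ and equal $1$ outside $D$, with $|\nabla\chi_D|\le C/\varepsilon$. The function $\tilde\psi=k+\chi_D(\psi-k)$ belongs to $H_0^1(N_\delta)$, and

$$\|\nabla\tilde\psi\|\le C\mathcal N(v'),\qquad \|v-i\tilde\psi w\|\le C\varepsilon\,\mathcal N(v').$$

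Poincaré's inequality gives $\|v\|\le C\delta\,\mathcal N(v')$.

By (6.4), $\langle\mathsf H\alpha,\alpha\rangle\ge(c\delta^{-2}-C)\|\alpha\|^2$ on a subspace of codimension at most one. The constants do not depend on $\delta$, so it remains to choose $\delta$ small. ∎

We fix this $\delta$ from now on.

### 6.3 Transverse perturbations

**Lemma 6.3.** Let $\beta\in H_0^1(N_\delta)$ be transverse, and either even or odd. Then $\langle\mathsf H\beta,\beta\rangle\ge-C\|\beta\|^2$. If moreover $\|\mathsf H\beta\|+\|\beta\|\le1$, then, extending $\beta$ by zero,

$$\int_{B(a,s)}|\beta|^2\le Cs^2\ln\frac2s\qquad(\varepsilon\le s\le1).\tag{6.7}$$

*Proof.* *Step 1: positive supersolutions.* We have

$$D^2f(q)[P,P]=(3|q|^2-1)|P|^2-6\operatorname{tr}(qP^2)+6(q:P)^2 .$$

In the components $(b_1,b_2)=(\beta_{23},\beta_{12})$, this and (5.2) give

$$\mathsf H=\mathsf H_0+\text{a bounded diagonal matrix},\qquad 
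\mathsf H_0=-\mathcal D+\kappa\begin{pmatrix}|w|^2-w_1&-w_2\\-w_2&|w|^2+w_1\end{pmatrix}.$$

In the even case take $\Psi=(w_2,\,1-w_1-3t)$. This represents $2\mathcal Jq$. Since $f$ is invariant under conjugation by rotations, $\mathsf H\Psi=0$.

In the odd case take $\Psi=(1+w_1,\,w_2)$. By (3.2),

$$\mathsf H_0\Psi=\Big(\frac{1-w_1-3t}{\cos^2y}-3\kappa t^2w_1,\ \ -\Big(\frac1{\cos^2y}+3\kappa t^2\Big)w_2\Big).$$

The first component is at least $-3\kappa t^2(1+w_1)$.

In both cases $\Psi$ has the parity of $\beta$. In $N\cap\{y>0\}$ its components are positive and satisfy $(\mathsf H\Psi)_k\ge-C\Psi_k$.

Multiply these inequalities by $b_k^2/\Psi_k$ and integrate by parts over $y>0$. The off-diagonal terms leave the nonnegative remainder $\kappa w_2\Psi_1\Psi_2(b_1/\Psi_1-b_2/\Psi_2)^2$. Hence

$$\langle\mathsf H\beta,\beta\rangle+C\|\beta\|^2\ge c\sum_{k=1}^2\int_{y>0}\Psi_k^2\,\big|\nabla(b_k/\Psi_k)\big|^2 .\tag{6.8}$$

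To justify this, first take $\beta$ smooth and compactly supported, with its component that is odd in $y$ vanishing near $y=0$. For the other component, $\Psi_k>0$ and $\partial_y\Psi_k=0$ on $y=0$, so there are no boundary terms. Density and Fatou's lemma give (6.8) in general. This proves the first claim.

*Step 2: the set $\mathcal G_\eta$.* Let $h_k=b_k/\Psi_k$, extended by zero. By (6.8) and Lemma 5.3, $\|\nabla h_k\|_{L^2(\mathcal G_\eta)}\le C_\eta$.

Since $\eta\le\frac12$, every ray issuing from a point of $\mathcal G_\eta$ with direction angle in $[\frac\pi6,\frac\pi3]$ stays in $\mathcal G_\eta$. Averaging over these rays gives

$$|h_k(\zeta)|\le C\int_{\mathcal G_\eta}\frac{|\nabla h_k(\zeta')|}{|\zeta-\zeta'|}\,d\zeta'\qquad(\zeta\in\mathcal G_\eta).$$

Split the integral at $|\zeta-\zeta'|=s$. Young's inequality for the near part and Cauchy–Schwarz for the far part yield

$$\int_{\mathcal G_\eta\cap B(a,s)}|\beta|^2\le C_\eta\,s^2\ln\frac2s .$$

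The same holds on the mirror image of $\mathcal G_\eta$.

*Step 3: the remaining set.* Let $\mathcal E$ be the part of $\{x>0\}$ outside $\mathcal G_\eta$ and its mirror image. Let $s=2^l\varepsilon\le1$, and decompose $B(a,s)$ into $B(a,\varepsilon)$ and dyadic annuli. The set $\mathcal E$ occupies a fraction at most $C\eta$ of each piece. Hölder's inequality and the scaled embedding $H^1\subset L^4$ give

$$\int_{\mathcal E\cap B(a,s)}|\beta|^2\le C\sqrt\eta\int_{B(a,s)}\big(|\beta|^2+r^2|\nabla\beta|^2\big).$$

Since $D^2f(q)\ge-Cd$, Lemma 5.2 bounds the potential of $\mathsf H$ below by $-C/r^2$. Test $\mathsf H\beta$ with $r^2\chi^2\beta$, where $\chi$ is a cutoff between $B(a,s)$ and $B(a,2s)$. Writing $I(s)=\int_{B(a,s)}|\beta|^2$, we obtain

$$\int_{B(a,s)}r^2|\nabla\beta|^2\le CI(2s)+Cs^4 .$$

For a sufficiently small fixed $\eta$, it follows that $I(s)\le Cs^2\ln\frac2s+\frac18I(2s)$. Iterating up to radii of order one proves (6.7). ∎

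## 7. Proof of Theorem B

The Jacobi field $J$ does not vanish at infinity. To make it admissible, we work on large balls with a free outer boundary.

Let $\Omega_R=\Omega\cap\{|X|<R\}$. Let $\mathcal Q_R$ be the form $\mathcal Q$ integrated over $\Omega_R$, on the $H^1$ fields that vanish on $|X|=1$. Consider its eigenvalues relative to $\int_{\Omega_R}\omega|P|^2$, where $\omega=|X|^{-4}$. The spectrum is discrete and splits according to the sectors. Eigenfunctions solve $\mathcal L_\xi P=\lambda\omega P$.

### 7.1 Estimates away from the ring

Let $Q$ be near $\mathcal U$, with leading eigenvector $\mathbf n$ and leading eigenvalue $\Lambda$. Put

$$T_Q=\{\mathbf v\otimes\mathbf n+\mathbf n\otimes\mathbf v:\mathbf v\perp\mathbf n\},$$

and write $P=P^\top+P^\perp$ with $P^\top\in T_Q$ and $P^\perp\perp T_Q$.

Conjugation by $I-2\mathbf n\otimes\mathbf n$ fixes $Q$ and has $T_Q$ as its $(-1)$-eigenspace. So $D^2f(Q)$ preserves this splitting, and it is uniformly positive on $T_Q^\perp$.

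Moreover $P^\top=[A,Q]$, where $A=\mathbf v'\otimes\mathbf n-\mathbf n\otimes\mathbf v'$ and $\mathbf v'=(\Lambda-Q)^{-1}\mathbf v\in\mathbf n^\perp$. Invariance of $f$ gives $D^2f(Q)\,[A,Q]=[A,Df(Q)]$. Therefore, wherever $Q=Q_\xi$ is near $\mathcal U$,

$$\frac1{2\xi^2}D^2f(Q)[P,P]\ \ge\ \frac c{\xi^2}|P^\perp|^2+[A,\Delta Q]:[A,Q]\ \ge\ \frac c{\xi^2}|P^\perp|^2-\frac{Cd}{\xi^2}|P|^2 .\tag{7.1}$$

If $P=0$ on $|X|=1$, radial integration bounds the mean of $|P|^2$ on every sphere by $C\int_{\Omega_R}|\nabla P|^2$. With (3.5), this gives for large $s$

$$\int_{s<|X|<R}\xi^{-2}d\,|P|^2\le C\Big(E_\xi(Q_\xi;\{|X|>s/2\})+s^{-1}\Big)\int_{\Omega_R}|\nabla P|^2 .\tag{7.2}$$

By (4.4), the coefficient is as small as we wish when $s$ is large and $\xi$ is small.

Combine (7.1), (7.2) and (3.4). If $P$ vanishes in a fixed neighbourhood of $\mathcal C$, then

$$\mathcal Q_R(P)\ge\int_{\Omega_R}\Big(\tfrac12|\nabla P|^2+c\xi^{-2}|P^\perp|^2-C\omega|P|^2\Big).\tag{7.3}$$

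Here $C$ depends on the neighbourhood, but not on $R$ or $\xi$.

### 7.2 Eigenfunctions with asymptotically nonpositive eigenvalue

**Proposition 7.1.** Let $\xi_j\to0$ and $R_j\to\infty$, and fix a sector with $m\le2$. Let $P_j$ be eigenfunctions in this sector with $\int\omega|P_j|^2=1$ and $\limsup\lambda_j\le0$. Then the sector is $(0,+)$, $(0,-)$ or $(1,-)$. In the last two cases $\lambda_j\to m^2-1$, and the sector contains no second such sequence orthogonal to $(P_j)$.

*Proof.* We pass to subsequences freely. Let $\alpha_j,\beta_j$ be the coefficients of $P_j$. The two expressions in (6.1) equal $\lambda_je^{-2x}\alpha_j$ and $\lambda_je^{-2x}\beta_j$.

*Step 1: bounds.* By (6.2) and Lemmas 6.2 and 6.3, $\mathsf H\ge-C$ on $H_0^1(N_\delta)$. Take smooth functions of $|\zeta|$ with $\chi_1^2+\chi_2^2=1$, where $\chi_1=1$ near $0$ and $\chi_1$ is supported in $|\zeta|<\delta$. Then

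$$\mathcal Q_R(P)=\sum_i\Big(\mathcal Q_R(\chi_iP)-\int|\nabla\chi_i|^2|P|^2\Big).$$

Together with (6.1) and (7.3), this shows that $\lambda_j\ge-C$.

Now let $\chi$ be a Lipschitz function of $|\zeta|$ that vanishes near $0$ and equals $1$ outside $N$. Testing the eigenvalue equation with $\chi^2P_j$ gives

$$\mathcal Q_{R_j}(\chi P_j)=\int_{\Omega_{R_j}}\big(|\nabla\chi|^2+\lambda_j\omega\chi^2\big)|P_j|^2 .\tag{7.4}$$

By (7.3), $\nabla(\chi P_j)$ is bounded in $L^2$ and $\chi P_j^\perp\to0$ in $L^2$. Thus

$$P_j\rightharpoonup P_\star=\mathbf v\otimes n+n\otimes\mathbf v\quad\text{in }H^1_{loc}(\overline\Omega\setminus\mathcal C),$$

where $\mathbf v\perp n$ and $\mathbf v=0$ on $\partial\Omega\setminus\mathcal C$.

The spherical means of $|\chi P_j|^2$ are bounded and $\omega$ is integrable. So the convergence is strong in $L^2(\omega)$ outside every neighbourhood of $\mathcal C$.

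*Step 2: the limiting inequality.* Apply the first inequality of (7.1) to $\chi P_j$. The corresponding matrices $A$ converge strongly in $L^2_{loc}$. By (3.4), $\Delta Q_{\xi_j}\rightharpoonup\Delta Q_\star$ weakly-$*$ in $L^\infty_{loc}(\overline\Omega\setminus\mathcal C)$. The tail is controlled by (7.2).

Since $n$ is harmonic, $\Delta Q_\star=-2|\nabla n|^2\,n\otimes n+2\sum_k\partial_kn\otimes\partial_kn$. With $A=\mathbf v\otimes n-n\otimes\mathbf v$, direct computation gives

$$|\nabla P_\star|^2+[A,\Delta Q_\star]:[A,Q_\star]=2\big(|\nabla\mathbf v|^2-|\nabla n|^2|\mathbf v|^2\big).$$

The same identity holds with $\chi\mathbf v$ in place of $\mathbf v$. Lower semicontinuity in (7.4) therefore yields

$$\int_\Omega n_3^2\,\big|\nabla(\chi\mathbf v/n_3)\big|^2=\int_\Omega|\nabla(\chi\mathbf v)|^2-|\nabla n|^2|\chi\mathbf v|^2\ \le\ \int_\Omega|\nabla\chi|^2|\mathbf v|^2 .\tag{7.5}$$

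The equality uses (3.6) and $-\Delta n_3=|\nabla n|^2n_3$. There is no boundary term at infinity. Indeed, (3.5) and (4.4) give $|\nabla n_3|\le C|n-e_3||\nabla n|=o(|X|^{-2})$, while $|\mathbf v|^2$ has bounded spherical means.

*Step 3: behaviour at the equator.* Fix a smooth radial cutoff $\chi_0$, supported in $|\zeta|<\delta$ and equal to $1$ for $|\zeta|\le\delta/2$. By Step 1, $\mathsf H(\chi_0\beta_j)$ is bounded in $L^2$. Lemma 6.3 gives, for small $s$,

$$\limsup_j\int_{N_s}|\beta_j|^2\le Cs^2\ln\frac2s .\tag{7.6}$$

Represent $\alpha_j$ by $(v_j,\tau_j)$. By (5.2) and the eigenvalue equation,

$$-\mathcal Dv_j-\kappa(1-|w|^2)v_j+2\kappa(w\cdot v_j)w$$

is bounded in $L^2(N)$. Take the scalar product with $iw$ and use (3.2). It follows that

$$\operatorname{div}\big(\rho\,(iw\cdot\nabla v_j-v_j\cdot i\nabla w)\big)$$

is bounded in $L^2(N)$. The limit of $(v_j,\tau_j)$ is tangent to $\mathcal U$, so it has the form $(i\psi w_\star,0)$. Hence $\psi$ and $\mathcal D\psi$ belong to $L^2(N)$, and $\psi=0$ on $\{x=0\}\setminus\{0\}$.

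Extend $\rho^{1/2}\psi$ oddly across $x=0$. The extension is in $L^2$, and its Laplacian is an $L^2$ function plus a distribution supported at $0$. That distribution lies in $H^{-2}_{loc}(\mathbb R^2)$, so it is a multiple of $\delta_0$. It is odd in $x$, so it vanishes. Thus $\psi$ is in $H^2$ near $0$, and in particular it is bounded there.

Together with (7.6), this gives

$$\int_{N_s}\big(|\alpha_\star|^2+|\beta_\star|^2\big)\le Cs^2\ln\frac2s ,$$

where $\alpha_\star,\beta_\star$ are the coefficients of $P_\star$.

*Step 4: the limit vanishes.* In (7.5) take $\chi=\min\{1,(2-k^{-1}\ln\ln\frac1{|\zeta|})_+\}$ near $0$, and $\chi=1$ elsewhere. By Step 3, the dyadic annulus $|\zeta|\simeq2^{-l}$ contributes at most $C/(k^2l)$ to the right side. Only $l\le Ce^{2k}$ occur, so the right side is $O(1/k)$.

Letting $k\to\infty$, we find that $\mathbf v/n_3$ is constant. It vanishes on the sphere, so $\mathbf v=0$.

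*Step 5: conclusion.* By Step 4 and (7.6), $\beta_j\to0$ in $L^2(N)$. Asymptotically, all the mass of $P_j$ is carried by $\alpha_j$ and concentrates at $\zeta=0$. By (7.3) and (7.4), also $\nabla P_j\to0$ in $L^2$ away from $\mathcal C$. Hence (6.1) gives

$$\big\|(\mathsf H-\lambda_j+m^2)(\chi_0\alpha_j)\big\|\to0,\qquad \|\chi_0\alpha_j\|\ge c .$$

So $\lambda_j-m^2$ is within $o(1)$ of the Dirichlet spectrum of $\mathsf H$ on planar fields of the given parity in $N_\delta$.

In the even case, (6.2) gives $\lambda_j\ge m^2-o(1)$, so $m=0$.

In the odd case, Lemma 6.2 gives $\lambda_j-m^2\to-1$, so $m\le1$. It also shows that $\chi_0\alpha_j$ is asymptotically a multiple of the first eigenfunction. The $L^2(\omega)$ product of two such sequences in the same sector therefore tends to $1$ in absolute value. They cannot be orthogonal. ∎

### 7.3 The Jacobi field at infinity

**Lemma 7.2.** For each fixed small $\xi$, $\ \liminf_{R\to\infty}\mathcal Q_R(J)\le0$.

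*Proof.* Let $s=|X|\to\infty$. By (3.5),

$$|\nabla Q|=o(s^{-3/2}),\qquad |Q-Q_\infty|=o(s^{-1/2}),\qquad d=O(s^{-3}).$$

With $J_\infty=[A_2,Q_\infty]\neq0$, it follows that $|J-J_\infty|^2=o(1/s)$.

The term $(A_2X)\cdot\nabla Q$ has zero mean on each sphere $|X|=s$. By equivariance, the spherical mean of $Q-Q_\infty$ is a multiple of $Q_\infty$. That multiple is $o(1/s)$, because

$$2(Q-Q_\infty):Q_\infty=|Q|^2-|Q_\infty|^2-|Q-Q_\infty|^2=O(d)+o(1/s).$$

So the spherical mean of $J-J_\infty$ is $o(1/s)$. Consequently the spherical mean $k(s)$ of $|J|^2$ satisfies $k(s)=|J_\infty|^2+o(1/s)$.

Since $\mathcal L_\xi J=0$ and $J=0$ on $\partial\Omega$, we have $\mathcal Q_R(J)=2\pi R^2k'(R)$. If this had a positive lower limit, integration would give $|J_\infty|^2-k(R)\ge c/R$ for large $R$, a contradiction. ∎

### 7.4 Counting the negative directions

We examine $\mathcal Q$ on compactly supported fields in each sector, for small $\xi$.

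*The sector $(0,+)$.* Here $\mathcal Q\ge0$ by minimality.

*The sectors $(1,+)$ and $(2,\pm)$.* Suppose there are negative directions along a sequence $\xi_j\to0$. Choose $R_j\to\infty$ so that $\Omega_{R_j}$ contains their supports. Then $\mathcal Q_{R_j}$ has a negative eigenvalue in that sector, contrary to Proposition 7.1.

*The sectors with $m\ge3$.* By density we may take fields supported away from the axis. Compare with the field having the same $\alpha,\beta$ and $m=2$. By (6.1), the difference of the two forms is

$$\pi(m-2)\int_\Sigma\frac{(m+2)(|\alpha|^2+|\beta|^2)+4\,\mathcal J\alpha:\beta}{\cos^2y}\,\rho .$$

This is nonnegative because $\mathcal J$ has norm $2$. Hence $\mathcal Q\ge0$ in these sectors.

*The sector $(1,-)$.* Suppose $\mathcal Q(P)<0$ for a compactly supported $P$ in this sector. For large $R$ we have $\mathcal Q_R(P,J)=0$. The fields $P$ and $J$ are linearly independent in $L^2(\Omega,\omega)$, because $J_\infty\ne0$.

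By Lemma 7.2 and the min–max principle, the second eigenvalue of $\mathcal Q_R$ in this sector is at most $\xi$ for some $R>1/\xi$. Proposition 7.1 excludes this along any sequence $\xi\to0$. Hence $\mathcal Q\ge0$ here too.

*The sector $(0,-)$.* By (6.3) there is a negative direction. A two-dimensional negative subspace would give two negative eigenvalues of $\mathcal Q_R$ for large $R$. Proposition 7.1 excludes this for small $\xi$.

The Morse index is therefore exactly one. So the negative spectrum of $\mathcal L_\xi$ is one simple eigenvalue $\lambda_\xi$, with a normalized eigenfunction $\Phi_\xi$ in the sector $(0,-)$.

By (6.3), $\limsup\lambda_\xi\le-1$. For the reverse bound, choose a compactly supported $P\neq0$ in this sector with

$$\mathcal Q(P)\le(1-\xi)\lambda_\xi\int|P|^2\le(1-\xi)\lambda_\xi\int\omega|P|^2 .$$

Take $R>1/\xi$ such that $\Omega_R$ contains its support. The first eigenvalue of $\mathcal Q_R$ in this sector is at most $(1-\xi)\lambda_\xi$, and it tends to $-1$ by Proposition 7.1. Thus $\lambda_\xi\to-1$.

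Finally, let $\widehat U_\xi$ be the $L^2(\Omega)$ normalization of the field in (6.3). The rest of the spectrum is nonnegative, so

$$\mathcal Q(\widehat U_\xi)\ge\lambda_\xi\,(\widehat U_\xi,\Phi_\xi)_{L^2}^2 .$$

Hence $|(\widehat U_\xi,\Phi_\xi)_{L^2}|\to1$. Since $\chi U-\mathbf 1_N\partial_yq$ is bounded in $L^2$ and $\|\chi U\|\to\infty$, this is the stated description of $\Phi_\xi$. Theorem B is proved. ∎

## References

1. S. Alama, L. Bronsard, D. Golovaty, X. Lamy, *Saturn ring defect around a spherical particle immersed in nematic liquid crystal*, Calc. Var. PDE 60 (2021); arXiv:2004.04973.
2. S. Alama, L. Bronsard, X. Lamy, *Minimizers of the Landau–de Gennes energy around a spherical colloid particle*, Arch. Ration. Mech. Anal. 222 (2016).
3. R. Alicandro, M. Ponsiglione, *Ginzburg–Landau functionals and renormalized energy: a revised Γ-convergence approach*, J. Funct. Anal. 266 (2014).
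4. F. Alouges, A. Chambolle, D. Stantejsky, *The Saturn ring effect in nematic liquid crystals with external field: effective energy and hysteresis*, Arch. Ration. Mech. Anal. 241 (2021).
5. N. André, I. Shafrir, *Asymptotic behavior of minimizers for the Ginzburg–Landau functional with weight, I and II*, Arch. Ration. Mech. Anal. 142 (1998).
6. A. Beaulieu, R. Hadiji, *A Ginzburg–Landau problem with weight having minima on the boundary*, Proc. Roy. Soc. Edinburgh A 128 (1998).
7. F. Bethuel, H. Brezis, F. Hélein, *Ginzburg–Landau Vortices*, Birkhäuser, 1994.
8. H. Brezis, F. Merle, T. Rivière, *Quantization effects for $-\Delta u=u(1-|u|^2)$ in $\mathbb R^2$*, Arch. Ration. Mech. Anal. 126 (1994).
9. Y. Chen, M. Struwe, *Existence and partial regularity results for the heat flow for harmonic maps*, Math. Z. 201 (1989).
10. M. del Pino, P. Felmer, M. Kowalczyk, *Minimality and nondegeneracy of degree-one Ginzburg–Landau vortex as a Hardy's type inequality*, Int. Math. Res. Not. (2004).
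11. Y. Huang, Y. Yu, *Biaxial disclinations around a spherical colloid*, arXiv:2601.12065.
12. R. Ignat, L. Nguyen, V. Slastikov, A. Zarnescu, *Stability of point defects of degree $\pm\frac12$ in a two-dimensional nematic liquid crystal model*, Calc. Var. PDE 55 (2016).
13. R. Jerrard, D. Spirn, *Refined Jacobian estimates for Ginzburg–Landau functionals*, Indiana Univ. Math. J. 56 (2007).
14. A. Majumdar, A. Zarnescu, *Landau–de Gennes theory of nematic liquid crystals: the Oseen–Frank limit and beyond*, Arch. Ration. Mech. Anal. 196 (2010).
15. P. Mironescu, *Les minimiseurs locaux pour l'équation de Ginzburg–Landau sont à symétrie radiale*, C. R. Acad. Sci. Paris 323 (1996).
16. E. Sandier, S. Serfaty, *Vortices in the Magnetic Ginzburg–Landau Model*, Birkhäuser, 2007.
17. E. Sandier, I. Shafrir, *On the symmetry of minimizing harmonic maps in $N$ dimensions*, Differential Integral Equations 6 (1993).
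18. H. Stark, *Director field configurations around a spherical particle in a nematic liquid crystal*, Eur. Phys. J. B 10 (1999).
19. Y. Yu, *Disclinations in limiting Landau–de Gennes theory*, Arch. Ration. Mech. Anal. 237 (2020).
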